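\documentclass{amsart}
\usepackage{amssymb,latexsym}
\usepackage{amsfonts}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\YM}{\operatorname{YM}}

\begin{document}
\title[The limiting energy and a strong Bogomolov inequality]{The limiting energy of the Yang-Mills flow and a strong Bogomolov inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider holomorphic bundles of all ranks over a simply connected compact K\"ahler manifold of dimension $n\geq 2$, assumed projective if $n\geq 3$. We show that, up to trivial direct summands, the rank is bounded by the limiting energy of the Yang-Mills flow. It follows that the discriminant of a stable sheaf of rank $r\geq 2$ is at least $\epsilon\, r^{n/(n-1)}$, where $\epsilon>0$ depends only on the K\"ahler manifold. The exponent is optimal on every polarized manifold. We also treat finite fundamental groups, Higgs fields of bounded nilpotency order, and Yang-Mills connections on simply connected four-manifolds.
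\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact K\"ahler manifold of complex dimension $n\geq 2$, and let $E$ be a holomorphic vector bundle of rank $r$ on $M$. The Yang-Mills energy of a Hermitian metric $H$ on $E$ is
\begin{equation}
\YM(H)=\int_M|F_H|^2\,\frac{\omega^n}{n!},
\end{equation}
where $F_H$ is the curvature of the Chern connection. The slope and the discriminant of a torsion-free sheaf $E$ of rank $r$ are the numbers
\begin{equation*}
\mu(E)=\frac{c_1(E)\cdot[\omega]^{n-1}}{r},\qquad
\Delta(E)=\big(2rc_2(E)-(r-1)c_1(E)^2\big)\cdot[\omega]^{n-2}.
\end{equation*}
Stability always means slope stability. A stable bundle carries a Hermitian-Einstein metric, by the theorem of Donaldson \cite{Do} and Uhlenbeck-Yau \cite{UY}. The trace-free part $F_H^0$ of its curvature satisfies
\begin{equation}\label{CW}
\int_M|F^0_H|^2\,\frac{\omega^n}{n!}=\frac{4\pi^2}{(n-2)!}\,\frac{\Delta(E)}{r},
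\end{equation}
which gives Bogomolov's inequality $\Delta(E)\geq 0$ (\cite{Bo}). Simpson \cite{Si} extended these results to Higgs bundles, and Bando and Siu \cite{BS} extended them to reflexive sheaves.

For an arbitrary bundle, Atiyah-Bott \cite{AB} and Bando-Siu \cite{BS} predicted that the limit of the Yang-Mills flow is determined by the Harder-Narasimhan-Seshadri filtration. This was established by Daskalopoulos \cite{Da} on curves, by Daskalopoulos and Wentworth \cite{DW} on surfaces, and by Jacob \cite{Ja} and Sibley \cite{Sib} in all dimensions. Li and Zhang \cite{LZ} proved it for Higgs bundles; see \cite{SW}, \cite{CLZZ}, \cite{JZ}, \cite{ZZ} for later developments. One consequence is an algebraic formula for the limiting energy. Let $Q_i$ be the quotients of the Harder-Narasimhan filtration of $E$, and set
\begin{equation}
e(E)=\frac{n}{(n-1)[\omega]^n}\sum_i\rank(Q_i)\,\mu(Q_i)^2-2\ch_2(E)\cdot[\omega]^{n-2}.
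\end{equation}
If $H(t)$ solves Donaldson's heat flow, which is gauge equivalent to the Yang-Mills flow, then
\begin{equation}\label{limit}
\lim_{t\to\infty}\YM(H(t))=\frac{4\pi^2}{(n-2)!}\,e(E).
\end{equation}
This follows from the Chern-Weil formula and \cite[Corollary 2.8, Theorem 5.16]{LZ} with zero Higgs field; see also \cite{Ja}, \cite{Sib}.

These theorems describe the limit once the bundle is given. They do not say which limits occur, that is, which Chern classes are carried by stable sheaves. On special manifolds Bogomolov's inequality is far from the truth. A stable sheaf satisfies $\Delta\geq r^2-1$ on $\mathbb{P}^2$ (\cite{DL}) and $\Delta\geq 2r^2-2$ on a K3 surface (\cite{Muk}). Both bounds come from Riemann-Roch and Serre duality, and they depend on the sign of the canonical bundle.

Douglas, Reinbacher and Yau \cite{DRY} proposed a bound of the form $\Delta\geq\epsilon r^2$, with an explicit $\epsilon$, on simply connected surfaces with ample or trivial canonical bundle. Counterexamples to such explicit bounds, on surfaces and threefolds, were given in \cite{CM}, \cite{Jar}, \cite{Na}. Nakashima \cite{Na} considered more generally bounds $\Delta\geq\epsilon r^l$, which he called strong Bogomolov inequalities. In connection with Bridgeland stability, Fu, Li and Zhao \cite{FLZ} conjectured that the Le Potier function of a surface with $b_1=0$ is discontinuous at slope zero. Dell \cite{De} found counterexamples, which have infinite fundamental group. Improvements of Bogomolov's inequality on hypersurfaces and on classes of Calabi-Yau threefolds were obtained in \cite{Li}, \cite{Ko}, \cite{FKLR} from the geometry of special curves and surfaces in them.

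We show that a strong Bogomolov inequality follows from the finiteness of the fundamental group alone, and we find its exponent in every dimension.

\medskip

{\bf Theorem 1.1. } {\it Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n\geq2$, and assume that $M$ is projective if $n\geq 3$.

(1) If $\pi_1(M)$ is finite, there is $\epsilon=\epsilon(M,\omega)>0$ such that every stable torsion-free sheaf $E$ of rank $r>|\pi_1(M)|$ satisfies
\begin{equation}\label{main}
\Delta(E)\geq\epsilon\, r^{\frac{n}{n-1}}.
\end{equation}

In the next two statements, $[\omega]$ is the class of an ample line bundle.

(2) For any fundamental group, there are a constant $C$ and stable bundles of arbitrarily large rank $r$ with $\Delta\leq Cr^{n/(n-1)}$.

(3) If $\pi_1(M)$ has finite quotients of arbitrarily large order, there are stable bundles of arbitrarily large rank with $\Delta=0$.}

\medskip

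Thus, among polarized manifolds with residually finite fundamental group, (\ref{main}) holds in large rank exactly when that group is finite. On every simply connected K\"ahler surface, including those of general type, we get $\Delta\geq\epsilon r^2$ for all $r\geq2$. The conjecture of Fu, Li and Zhao follows for surfaces with finite fundamental group (Corollary 6.1).

Theorem 1.1 comes from a statement about the limiting energy which does not require stability.

\medskip

{\bf Theorem 1.2. } {\it Let $(M,\omega)$ be as in Theorem 1.1, with $M$ simply connected. There is $C=C(M,\omega)$ such that every holomorphic vector bundle $E$ on $M$ splits as
\begin{equation}
E\simeq\cO_M^{\oplus a}\oplus E',\qquad \rank E'\leq C\,e(E)^{n-1}.
\end{equation}}

\medskip

For example, a semistable bundle with $c_1=0$ and no trivial summand has rank at most $C(c_2\cdot[\omega]^{n-2})^{n-1}$.

For a Higgs field $\phi$, let $\phi^{(k)}:E\to E\otimes(\Omega^1_M)^{\otimes k}$ denote its $k$-fold composite. The next theorem applies in particular to systems of Hodge bundles of length at most $\ell$.

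\medskip

{\bf Theorem 1.3. } {\it Let $(M,\omega)$ be as in Theorem 1.2. For each $\ell\geq1$ there is $\epsilon_\ell>0$ such that every stable Higgs bundle $(E,\phi)$ of rank $r\geq2$ with $\phi^{(\ell)}=0$ satisfies $\Delta(E)\geq\epsilon_\ell\, r^{n/(n-1)}$.}

\medskip

In real dimension four the method does not need a complex structure.

\medskip

{\bf Theorem 1.4. } {\it Let $Y$ be a closed simply connected Riemannian four-manifold. There is $C=C(Y)$ such that every Yang-Mills connection $A$ on a Hermitian bundle of rank $r$ over $Y$ has at least $r-C\int_Y|F_A|^2$ linearly independent parallel sections.}

\medskip

The gap theorems of Bourguignon-Lawson \cite{BL} and Feehan \cite{Fe} bound the energy of a non-flat Yang-Mills connection from below by a constant. Theorem 1.4 gives a bound which grows linearly with the rank. In particular, an irreducible $SU(r)$ instanton on $Y$, $r\geq 2$, has charge at least $\epsilon r$. On the round sphere, Atiyah, Hitchin and Singer \cite{AHS} proved this with the sharp value $\epsilon=1/2$.

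Our constants are not explicit. We do not know whether projectivity is needed when $n\geq3$, or whether $\epsilon_\ell$ can be taken independent of $\ell$.

Here is an outline of the proof. Since the rank is unbounded, compactness arguments are not available, and every estimate has to be independent of the rank. Write $\cE$ for the energy. There are three steps.

In the first step, simple connectivity gives a map from the trivial bundle to $E$ which is parallel and unitary up to an error controlled by $\cE$. For curvature which is uniformly small in the operator norm, this is the argument by which Gromov \cite{Gr} showed that simply connected manifolds have finite $K$-area. We have only an integral bound, so we average over the choice of paths.

In the second step, on a four-manifold, we compare Laplace operators on $E$ with those on the trivial bundle. Their eigenvalue counting functions differ by at most $C\cE$. The tool is a matrix-valued Cwikel-Lieb-Rozenblum inequality, for which the $L^2$ norm of the curvature is the critical quantity. (An inequality of this type was applied to the index of Yang-Mills connections in \cite{GKS}.) So there are about $r$ small eigenvalues on sections, and at most $C\cE$ on one-forms. A non-zero eigenvalue on sections is also an eigenvalue on one-forms. Hence all but $C\cE$ of the small eigenvalues are exactly zero.

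In the third step, we extend the resulting holomorphic sections from a surface to $M$. Each additional dimension costs one factor of $\cE$.

Section 2 contains the rank-independent estimates. In Section 3 we construct sections in real dimension four and prove Theorem 1.4. Theorem 1.2 is proved in Section 4. In Section 5 we normalize the slope and estimate the Higgs field, and in Section 6 we deduce Theorems 1.1 and 1.3.

\section{Analytic preliminaries and rank-independent estimates}

For a linear map $P$ between Hermitian vector spaces, $|P|=(\tr P^*P)^{1/2}$ is the Hilbert-Schmidt norm and $|P|_{\op}$ is the operator norm. We write $\|\cdot\|$ for the $L^2$ norm formed with $|\cdot|$, and $(\cdot,\cdot)$ for the $L^2$ inner product. The letter $C$ denotes positive constants which may change from line to line. They depend on the base manifold and on the data which are fixed in each statement. {\it They never depend on the variable bundle, its rank or its connection.}

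In this section $Y$ is a closed connected Riemannian manifold, and $V$ is a Hermitian bundle of rank $r$ on $Y$ with a unitary connection $\nabla$ of curvature $F$.

The first lemma is a Cwikel-Lieb-Rozenblum inequality. Operator-valued versions are due to Hundertmark \cite{Hu} and Frank \cite{Fr}. We include a proof, by the method of Rumin \cite{Ru} as used in \cite{Fr}, because the uniformity of the constant is essential.

\medskip

{\bf Lemma 2.1. } {\it Suppose that $\dim Y=4$. Let $W$ be a continuous self-adjoint endomorphism of $V$. Let $\cS$ be a finite-dimensional space of smooth sections such that
\begin{equation}\label{neg}
\|\nabla u\|^2+\|u\|^2\leq (Wu,u)\qquad\text{for all }u\in\cS.
\end{equation}
Then $\dim\cS\leq C\|W\|^2$.}

\medskip

{\bf Proof. } Set $T=\nabla^*\nabla+1$. The semigroup $e^{-t\nabla^*\nabla}$ is dominated pointwise by the scalar heat semigroup (\cite{HSU}). Hence $\sup|e^{-tT}u|\leq Ct^{-1}\|u\|$ for all $t>0$. If $u$ is a sum of eigensections of $T$ with eigenvalues in $[2^k,2^{k+1})$, it follows that
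$$\sup|u|\leq C2^k\|u\|\leq C2^{k/2}(Tu,u)^{1/2}.$$
For general $u$, write $u=u_{\leq\tau}+u_{>\tau}$ for the spectral decomposition at $\tau>0$. Summing over dyadic intervals, we obtain a constant $C_0=C_0(Y)$ with
\begin{equation}\label{low}
\sup|u_{\leq\tau}|^2\leq C_0\tau\,(Tu,u).
\end{equation}

Choose a basis $u_1,\dots,u_m$ of $\cS$ which is orthonormal for $(T\cdot,\cdot)$. Let $U(y):\mathbb{C}^m\to V_y$ be the map with columns $u_i(y)$, and define $U_{\leq\tau}(y)$ and $U_{>\tau}(y)$ in the same way. By (\ref{low}), $|U_{\leq\tau}(y)|_{\op}\leq\sqrt{C_0\tau}$. Let $s_j(y)$ be the singular values of $U(y)$. Applying $U_{>\tau}(y)$ to an orthonormal basis of singular vectors gives
$$|U_{>\tau}(y)|^2\geq\sum_j\big(s_j(y)-\sqrt{C_0\tau}\big)_+^2 .$$
Since $\int_0^\infty\|u_{>\tau}\|^2d\tau=(Tu,u)$, integration in $y$ and $\tau$ yields
$$m\geq\frac1{6C_0}\int_Y\sum_js_j^4=\frac{1}{6C_0}\|UU^*\|^2 .$$
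On the other hand, (\ref{neg}) gives $m\leq\int_Y\tr(WUU^*)\leq\|W\|\,\|UU^*\|$. Therefore $m\leq 6C_0\|W\|^2$.
\hfill $\Box$

\medskip

We will use the following averaging device. Choose vector fields $Z_1,\dots,Z_K$ which span every tangent space of $Y$, and let $f_\theta$ be the time-one flow of $\sum\theta_iZ_i$. Fix a small closed ball $\Omega\subset\mathbb{R}^K$ about the origin, such that $\theta\mapsto f_\theta(y)$ is a submersion near $\Omega$ for every $y$. The diffeomorphisms $f_\theta$, $\theta\in\Omega$, are uniformly bi-Lipschitz. By the coarea formula and compactness,
\begin{equation}\label{avg}
\int_\Omega w(f_\theta(y))\,d\theta\leq C\int_Yw
\end{equation}
for every $y\in Y$ and every measurable function $w\geq0$.

The next lemma allows non-unitary connections, which are needed for Higgs bundles.

\medskip

{\bf Lemma 2.2. } {\it Let $Y$ be simply connected, of any dimension, and fix $b\geq0$. Let $D=\nabla+\psi$, where $\psi$ is a one-form with values in self-adjoint endomorphisms and $|\psi|_{\op}\leq b$. There are a smooth bundle map $\Phi:Y\times\mathbb{C}^r\to V$ and a measurable function $\sigma\geq 0$ such that
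\begin{equation}\label{frame}
\|D\Phi\|^2+\|\sigma\|^2\leq C\|F_D\|^2,
\end{equation}
and such that for each $y$ there is an isomorphism $P:\mathbb{C}^r\to V_y$ with
$$|\Phi(y)-P|\leq\sigma(y),\qquad |P|_{\op}+|P^{-1}|_{\op}\leq C.$$
If $\psi=0$, then $P$ is unitary and $|\Phi|_{\op}\leq1$.}

\medskip

{\bf Proof. } Fix $y_0\in Y$, a finite cover by small geodesic balls $B_\alpha$, and a subordinate partition of unity $\chi_\alpha$. For $y\in B_\alpha$, let $\gamma_{\alpha,y}$ be a fixed smooth path from $y_0$ to the center of $B_\alpha$, followed by the radial geodesic to $y$.

For $y\in B_\alpha\cap B_\beta$ there is a piecewise smooth homotopy $u_{\alpha\beta y}:[0,1]^2\to Y$ from $\gamma_{\alpha,y}$ to $\gamma_{\beta,y}$, with fixed end points, whose Lipschitz constant is bounded independently of $y$. Indeed, by the Arzel\`a-Ascoli theorem, the loops formed by these pairs of paths are all $C^0$-close to members of one finite set of loops, and each of those is contractible.

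For $\theta\in\Omega$, consider the connection $D^\theta=f_\theta^*D$ on $f_\theta^*V$. Identify the fiber over $y_0$ unitarily with $\mathbb{C}^r$, and let $P^\theta_\alpha(y)$ be parallel transport along $\gamma_{\alpha,y}$. Parallel transport along a path of bounded length has bounded operator norm, since $|\psi|_{\op}\leq b$. For a family of paths $t\mapsto u(s,t)$ starting at $y_0$, the covariant $s$-derivative of the parallel transport is
$$\int_0^1P_{t\to1}\,F_{D^\theta}(\partial_tu,\partial_su)\,P_{0\to t}\,dt,$$
where $P_{t\to t'}$ denotes transport along the path. Using $|PQ|\leq|P|_{\op}|Q|$ and $|PQ|\leq|P||Q|_{\op}$, we get
\begin{align*}
|D^\theta P^\theta_\alpha|^2(y)&\leq C\int_0^1|F_D|^2\big(f_\theta(\gamma_{\alpha,y}(t))\big)\,dt,\\
|P^\theta_\alpha-P^\theta_\beta|^2(y)&\leq C\int_{[0,1]^2}|F_D|^2\big(f_\theta(u_{\alpha\beta y}(s,t))\big)\,ds\,dt .
\end{align*}
For each fixed $y$, (\ref{avg}) shows that the integrals of the left hand sides over $\Omega$ are at most $C\|F_D\|^2$. Integrating also over $y$, we find one value of $\theta$ for which
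$$\sum_\alpha\int_{B_\alpha}|D^\theta P^\theta_\alpha|^2+\sum_{\alpha,\beta}\int_{B_\alpha\cap B_\beta}|P^\theta_\alpha-P^\theta_\beta|^2\leq C\|F_D\|^2 .$$

Put $\Phi=\sum\chi_\alpha P_\alpha^\theta$, and let $\sigma(y)$ be the largest of the numbers $|P^\theta_\alpha-P^\theta_\beta|(y)$ with $y\in B_\alpha\cap B_\beta$. On $B_\beta$ we have $|\Phi-P^\theta_\beta|\leq\sigma$ and
$$D^\theta\Phi=\sum_\alpha d\chi_\alpha\otimes(P^\theta_\alpha-P^\theta_\beta)+\sum_\alpha\chi_\alpha D^\theta P^\theta_\alpha .$$
If $\psi=0$, then $\Phi$ is a convex combination of unitary maps. This proves the assertions for $D^\theta$. Transporting $\Phi$ and $\sigma$ by $f_\theta$ proves them for $D$.
\hfill $\Box$

\medskip

For a bundle map $\Psi$, set $Q_\Psi=\sum_i(\nabla_i\Psi)^*\nabla_i\Psi$, where $i$ runs over a local orthonormal frame of $TY$.

\medskip

{\bf Lemma 2.3. } {\it If $Y$ is simply connected, there is a smooth $\Phi:Y\times\mathbb{C}^r\to V$ with $|\Phi|_{\op}\leq1$, such that for $\Psi=\Phi$ and for $\Psi=\Phi^*$,
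\begin{equation}\label{L4}
\|1-\Psi^*\Psi\|+\|Q_\Psi\|\leq C\|F\|.
\end{equation}}

\medskip

{\bf Proof. } Let $\Phi_0$ be given by Lemma 2.2 with $\psi=0$, and put $\Phi=e^{-\nabla^*\nabla}\Phi_0$. For every unit vector $v\in\mathbb{C}^r$ we have $|\Phi_0v|\leq1$, so $|\Phi v|\leq1$ by domination of the semigroup. The spectral theorem gives
\begin{equation}\label{smooth}
\|\Phi-\Phi_0\|+\|\nabla\Phi\|+\|\nabla^*\nabla\Phi\|\leq C\|\nabla\Phi_0\|\leq C\|F\| .
\end{equation}
Since $|1-\Psi^*\Psi|\leq2\sigma+2|\Phi-\Phi_0|$, the first term in (\ref{L4}) is bounded as stated.

Let $|\cdot|_4$ denote the Schatten $4$-norm. From $0\leq(\nabla_i\Phi)^*\nabla_i\Phi\leq Q_\Phi$ we get
\begin{equation}\label{S4}
|\nabla_i\Phi|_4^2\leq|Q_\Phi|,\qquad |Q_{\Phi^*}|\leq C|Q_\Phi| .
\end{equation}
Integration by parts gives
$$\|Q_\Phi\|^2=-\sum_i\int_Y\tr\big(\Phi^*\,\nabla_i(\nabla_i\Phi\cdot Q_\Phi)\big).$$
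After expansion, each term is the trace of a product of $\Phi^*$, one second derivative and two first derivatives of $\Phi$ or $\Phi^*$. H\"older's inequality for Schatten norms, with exponents $\infty,2,4,4$, bounds it by $|\nabla^2\Phi||Q_\Phi|$. Hence
\begin{equation}\label{GN}
\|Q_\Phi\|\leq C\|\nabla^2\Phi\| .
\end{equation}
Next, write $F_{ij}=[\nabla_i,\nabla_j]$ and sum over all $i,j$. Commuting derivatives gives
$$\|\nabla^2\Phi\|^2=\|\nabla^*\nabla\Phi\|^2+\frac12\int_Y|F_{ij}\Phi|^2-\int_Y\big\langle F_{ij}\nabla_i\Phi+Ric_{ij}\nabla_i\Phi,\nabla_j\Phi\big\rangle .$$
By (\ref{S4}), $|\langle F_{ij}\nabla_i\Phi,\nabla_j\Phi\rangle|\leq C|F||Q_\Phi|$. With (\ref{smooth}) and (\ref{GN}), we obtain
$$\|\nabla^2\Phi\|^2\leq C\|F\|^2+C\|F\|\,\|\nabla^2\Phi\| .$$
Thus $\|\nabla^2\Phi\|\leq C\|F\|$, and (\ref{L4}) follows from (\ref{GN}) and (\ref{S4}).
\hfill $\Box$

\medskip

For a self-adjoint Laplace type operator $L$, let $N(L,\lambda)$ be the number of its eigenvalues in $(-\infty,\lambda]$, counted with multiplicity. The following proposition is our main analytic tool.

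\medskip

{\bf Proposition 2.4. } {\it Let $Y$ be simply connected and four-dimensional. Fix a Hermitian bundle $B$ with a unitary connection, a smooth self-adjoint endomorphism $\cR$ of $B$, and a real number $\lambda$ which is not an eigenvalue of $L_0=\nabla^*\nabla+\cR$. For every $V$ and every smooth self-adjoint endomorphism $\cF$ of $B\otimes V$, the operator $L=\nabla^*\nabla+\cR+\cF$ on $B\otimes V$ satisfies
\begin{equation}\label{count}
\big|N(L,\lambda)-r\,N(L_0,\lambda)\big|\leq C\big(\|F\|^2+\|\cF\|^2\big).
\end{equation}}

\medskip

{\bf Proof. } Choose $\eta>0$ such that $L_0$ has no eigenvalue in $[\lambda-\eta,\lambda+\eta]$, and take $\Phi$ from Lemma 2.3. Let $(L_1,L_2,\Psi,\tau)$ be either
$$(L,\ L_0^{\oplus r},\ 1\otimes\Phi^*,\ \lambda)\qquad\text{or}\qquad(L_0^{\oplus r},\ L,\ 1\otimes\Phi,\ \lambda-\eta).$$
Write $L_k=\nabla^*\nabla+\cR+\cF_k$, so that $\cF_k$ is $\cF$ or $0$. It is enough to prove, in both cases, that
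\begin{equation}\label{onesided}
N(L_1,\tau)-N(L_2,\tau+\eta)\leq C\big(\|F\|^2+\|\cF\|^2\big).
\end{equation}

Let $\cS$ consist of those $u$ in the spectral subspace $\{L_1\leq\tau\}$ for which $\Psi u$ is orthogonal to the spectral subspace $\{L_2\leq\tau+\eta\}$. The left hand side of (\ref{onesided}) is at most $\dim\cS$. Since $|\Psi|_{\op}\leq1$, for every $\kappa>0$ we have
$$\|\nabla(\Psi u)\|^2\leq(1+\kappa)\|\nabla u\|^2+(1+\kappa^{-1})(Q_\Psi u,u).$$
Moreover $\Psi$ commutes with $\cR$. So for $u\in\cS$,
\begin{equation}\label{a}
\begin{split}
0&\leq\big((L_2-\tau-\eta)\Psi u,\Psi u\big)\\
&\leq\big((L_1-\tau)u,u\big)-\eta\|u\|^2+\kappa\|\nabla u\|^2+(W_\kappa u,u)\\
&\leq-\eta\|u\|^2+\kappa\|\nabla u\|^2+(W_\kappa u,u),
\end{split}
\end{equation}
where
$$W_\kappa=(1+\kappa^{-1})Q_\Psi+(\tau+\eta-\cR)(1-\Psi^*\Psi)+\Psi^*\cF_2\Psi-\cF_1 .$$
The inequality $(L_1u,u)\leq\tau\|u\|^2$ also gives
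\begin{equation}\label{b}
\|\nabla u\|^2\leq C_1\|u\|^2-(\cF_1u,u),\qquad C_1=1+|\tau|+\sup|\cR|_{\op}.
\end{equation}
Take $\kappa=\eta/(2C_1)$. Then (\ref{a}) and (\ref{b}) imply $\frac\eta2\|u\|^2\leq((W_\kappa-\kappa\cF_1)u,u)$. Using (\ref{b}) once more, we see that (\ref{neg}) holds on $\cS$ with
$$W=2\eta^{-1}(C_1+1)(W_\kappa-\kappa\cF_1)-\cF_1 .$$
By Lemma 2.3, $\|W\|\leq C(\|F\|+\|\cF\|)$. Lemma 2.1 now gives (\ref{onesided}).
\hfill $\Box$

\medskip

{\bf Remark 2.5. } {\it The constants above involve only the scalar heat kernel bound, the Ricci curvature, the paths and vector fields chosen on $Y$, the rank of $B$, $\sup|\cR|_{\op}$, $\lambda$ and $\eta$. They are therefore uniform when the metric and $L_0$ vary in a compact smooth family, provided $\lambda$ stays outside the spectrum of $L_0$.}

\section{Existence of sections in real dimension four}

{\bf Proof of Theorem 1.4. } Since $b_1(Y)=0$, the Hodge Laplacian $\nabla^*\nabla+Ric$ on one-forms is positive. Choose $\lambda>0$ below its first eigenvalue and below the first positive eigenvalue of the Laplacian on functions.

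On one-forms with values in the bundle, set $L=\nabla^*\nabla+Ric+\cF$, where $(\cF\alpha)_j=2\sum_iF_{ij}\alpha_i$. The endomorphism $\cF$ is self-adjoint, and $|\cF|\leq C|F|$. Proposition 2.4, applied to sections and to one-forms, gives
$$N(\nabla^*\nabla,\lambda)\geq r-C\|F\|^2,\qquad N(L,\lambda)\leq C\|F\|^2 .$$
For every section $s$, commuting derivatives gives
$$L(\nabla s)=\nabla(\nabla^*\nabla s)+(D_A^*F_A)s .$$
The last term vanishes, because $A$ is a Yang-Mills connection. So $\nabla$ maps each eigenspace of $\nabla^*\nabla$ with positive eigenvalue injectively into the corresponding eigenspace of $L$. Hence $\dim\ker\nabla\geq N(\nabla^*\nabla,\lambda)-N(L,\lambda)\geq r-C\|F\|^2$.
\hfill $\Box$

\medskip

On a K\"ahler surface, integrability takes the place of the Yang-Mills equation. We write $\Box=2(\overline\partial^*\overline\partial+\overline\partial\,\overline\partial^*)$.

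\medskip

{\bf Proposition 3.1. } {\it Let $S$ be a simply connected compact K\"ahler surface. Let $(E,H)$ be a Hermitian holomorphic bundle of rank $r$ on $S$, and put $\cE=\YM(H)$.

(1) The natural pairing $H^0(S,E)\times H^0(S,E^*)\to\mathbb{C}$ has rank at least $r-C\cE$.

(2) If $B$ is a fixed Hermitian holomorphic bundle with $H^0(S,B)=0$, then $h^0(S,B\otimes E)\leq C\cE$.}

\medskip

{\bf Proof. } Put $K=\sqrt{-1}\Lambda_\omega F_H$. On sections of $E$ we have $\Box_0=\nabla^*\nabla-K$. More generally, by the Weitzenb\"ock formula, $\Box$ on $(0,q)$-forms with values in $B\otimes E$ has the form required in Proposition 2.4. Here $L_0$ is the operator $\Box$ of $B$, and $|\cF|\leq C|F_H|$. Taking $q=0$ and $\lambda=0$ proves (2).

For (1), note that $H^1(S,\cO_S)=0$. Choose $\lambda>0$ such that $2\lambda$ lies below the first eigenvalue of $\Box$ on scalar $(0,1)$-forms, and below the first positive eigenvalue on functions. Let $\Box_1$ be the operator on $(0,1)$-forms with values in $E$. By Proposition 2.4,
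\begin{equation}\label{three}
N(\Box_0,\lambda)\geq r-C\cE,\qquad N(\Box_1,\lambda)\leq C\cE,\qquad N(\nabla^*\nabla,2\lambda)\leq r+C\cE,
\end{equation}
where $\nabla^*\nabla$ acts on sections of $E$. The operator $\overline\partial$ maps each eigenspace of $\Box_0$ with positive eigenvalue injectively into the corresponding eigenspace of $\Box_1$. Thus $h^0(S,E)\geq r-C\cE$. The same holds for $E^*$.

Let $\cH_+$ and $\cH_-$ be the spaces of sections of $E$ with $\overline\partial u=0$ and $\partial_Hu=0$ respectively. The metric identifies $\cH_-$ antilinearly with $H^0(S,E^*)$. The pairing in (1) then becomes the $L^2$ inner product on $\cH_+\times\cH_-$, divided by the volume. On $\cH_\pm$ we have $\|\nabla u\|^2=\pm(Ku,u)$.

Diagonalize the form $\|\nabla u\|^2$ on $\cH_\pm$ with respect to the $L^2$ inner product, and let $\cH_\pm'$ be the sum of the eigenspaces with eigenvalue at most $\lambda$. On the sum of the other eigenspaces,
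$$\|\nabla u\|^2+\|u\|^2\leq\pm(1+\lambda^{-1})(Ku,u).$$
By Lemma 2.1, $\dim\cH'_\pm\geq r-C\cE$.

Let $\mathcal{K}=\cH_+'\cap\cH_-^\perp$. For $u\in\mathcal{K}$ and $v\in\cH_-'$,
$$\|\nabla(u+v)\|^2\leq2\lambda(\|u\|^2+\|v\|^2)=2\lambda\|u+v\|^2 .$$
The min-max principle and (\ref{three}) give $\dim\mathcal{K}+\dim\cH_-'\leq r+C\cE$, so $\dim\mathcal{K}\leq C\cE$. The rank of the pairing is at least $\dim\cH_+'-\dim\mathcal{K}\geq r-C\cE$.
\hfill $\Box$

\medskip

We also need a quantitative form of Kodaira's vanishing theorem.

\medskip

{\bf Lemma 3.2. } {\it In the situation of Proposition 3.1, suppose that $\omega$ is the Chern form of a Hermitian line bundle $\cO(1)$. Then $h^1(S,E(-j))\leq C\cE$ for all $j\geq1$, with $C$ independent of $j$.}

\medskip

{\bf Proof. } Let $\alpha$ be a harmonic $(0,1)$-form with values in $E(-j)$. On one-forms of a surface we have $[\omega\wedge\,,\Lambda_\omega]=-1$. The Akizuki-Nakano identity and the Weitzenb\"ock formula therefore give
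$$2\pi j\|\alpha\|^2\leq(W_1\alpha,\alpha),\qquad \|\nabla\alpha\|^2\leq Cj\|\alpha\|^2+(W_2\alpha,\alpha),$$
where $W_1$ and $W_2$ are self-adjoint and $|W_1|+|W_2|\leq C|F_H|$. So (\ref{neg}) holds on the space of harmonic forms with $W=CW_1+W_2$. The constant of Lemma 2.1 does not depend on the connection, and hence not on $j$.
\hfill $\Box$

\section{Splitting off trivial summands}

The following is the analytic form of Theorem 1.2. Recall that a reflexive sheaf is locally free outside an analytic set of codimension at least three.

\medskip

{\bf Theorem 4.1. } {\it Let $(M,\omega)$ be as in Theorem 1.2. Let $E$ be a reflexive sheaf with singular set $\Sigma$, and let $H$ be a smooth Hermitian metric on $E|_{M\setminus\Sigma}$ with $\cE=\YM(H)<\infty$. Then $E\simeq\cO_M^{\oplus a}\oplus E'$, and
\begin{equation}\label{split}
\rank E'\leq C\cE^{n-1},\qquad h^0(M,E\otimes\Omega^1_M)\leq C\cE^{n-1}.
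\end{equation}}

\medskip

{\bf Proof. } Suppose that the pairing $H^0(M,E)\times H^0(M,E^*)\to\mathbb{C}$ has rank $a$. Then there are maps $\cO_M^{\oplus a}\to E\to\cO_M^{\oplus a}$ whose composite is the identity, so $\cO_M^{\oplus a}$ is a direct summand. For $n=2$ the theorem thus follows from Proposition 3.1, since $H^0(M,\Omega_M^1)=0$.

Let $n\geq3$. It is enough to prove (\ref{split}) with $C\cE(1+\cE)^{n-2}$ on the right. Indeed, the left hand sides are integers, so either they vanish or $\cE$ is bounded below. A change of K\"ahler metric changes $\cE$ by a bounded factor. We may therefore take $\omega$ to be the Fubini-Study form of a projective embedding, with $[\omega]=c_1(\cO(1))$.

\smallskip

{\it Step 1. Choice of linear sections.} An ordered collection of $n-1$ general hyperplanes determines a flag
$$M=M_n\supset M_{n-1}\supset\cdots\supset M_2=S\supset M_1=Z,\qquad\dim M_m=m .$$
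Give the set of collections the unitarily invariant product probability measure. By Crofton's formula, the mean value of $\int_{M_m}w\,\omega^m$ is $\int_Mw\,\omega^n$ for every measurable $w\geq0$.

Fix, independently of $E$, a small closed ball $\mathcal{U}$ of collections for which all the intersections are transverse. On a subset of $\mathcal{U}$ of positive measure,
\begin{equation}\label{slice}
\int_S|F_H|^2\omega^2+\int_Z|F_H|^2\omega\leq C\cE .
\end{equation}
For almost every collection, $S$ is disjoint from $\Sigma$, and the restrictions of $E$ and $E^*$ to all $M_m$ are reflexive (\cite[Corollary 1.1.14]{HL}). We fix a collection with all these properties.

The surface $S$ is simply connected by the Lefschetz theorem. Its conormal bundle is $\cO_S(-1)^{\oplus(n-2)}$, so $H^0(S,\Omega^1_M|_S)=0$. By Remark 2.5, Proposition 3.1 (with $B=\Omega^1_M|_S$) and Lemma 3.2 hold on $S$ with constants which are uniform over $\mathcal{U}$.

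\smallskip

{\it Step 2. Vanishing on $S$.} We claim that there is an integer $J\leq C(1+\cE)$ such that
\begin{equation}\label{van}
h^1(S,E(-j))\leq C\cE\ \ \text{for }j\geq1,\qquad h^1(S,E(-j))=0\ \ \text{for }j>J .
\end{equation}
The first assertion is Lemma 3.2. For the second we use Mumford's regularity argument (\cite[Lecture 14]{Mum}).

A non-zero section of $E(-j)|_Z$, with $j\geq1$, spans a line subbundle of $E|_Z$ of degree at least $j$. By the Gauss-Codazzi equation and (\ref{slice}), every line subbundle has degree at most $C\cE^{1/2}$. Put $G=E^*|_S\otimes K_S$. By adjunction and Serre duality,
$$H^1(Z,G(j-1))^*=H^0(Z,E(2-j)).$$
So there is an integer $j_0$ with $3\leq j_0\leq3+C\cE^{1/2}$ such that this group vanishes for all $j\geq j_0$. For such $j$ we have an exact sequence
$$H^0(S,G(j))\xrightarrow{\ \rho_j\ }H^0(Z,G(j))\to H^1(S,G(j-1))\to H^1(S,G(j))\to0 .$$
Since $G|_Z$ is $j_0$-regular, $H^0(Z,G(j+1))$ is spanned by products of linear forms with elements of $H^0(Z,G(j))$. If one $\rho_j$ is surjective, then so are all the later ones, and Serre's vanishing theorem forces $H^1(S,G(j-1))=0$. Hence the numbers $h^1(S,G(j))=h^1(S,E(-j))$, for $j\geq j_0-1$, decrease strictly until they reach zero. The first of them is at most $C\cE$. This proves (\ref{van}).

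\smallskip

{\it Step 3. Extension of sections.} For $m\geq3$, the restriction sequence gives
$$h^1(M_m,E(-j))\leq h^1(M_m,E(-j-1))+h^1(M_{m-1},E(-j)).$$
A reflexive sheaf on $M_m$ has depth at least two at every closed point. So $H^1(M_m,E(-j))=0$ for large $j$, by the lemma of Enriques-Severi-Zariski. It follows that
$$h^1(M_m,E(-j))\leq\sum_{i\geq j}h^1(M_{m-1},E(-i)).$$
By (\ref{van}) and induction on $m$, this number vanishes for $j>J$ and is at most $C\cE J^{m-2}$ for $j\geq1$.

The cokernel of $H^0(M_m,E)\to H^0(M_{m-1},E)$ embeds in $H^1(M_m,E(-1))$. Consequently the image of $H^0(M,E)$ in $H^0(S,E)$ has codimension at most $C\cE(1+\cE)^{n-2}$. The same holds for $E^*$. Restriction preserves the pairing, whose values are constant functions. By Proposition 3.1, the rank of the pairing on $M$ is at least $r-C\cE(1+\cE)^{n-2}$. This proves the first inequality in (\ref{split}).

\smallskip

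{\it Step 4. One-forms.} Put $G'=E\otimes\Omega^1_M$. Proposition 3.1 gives $h^0(S,G')\leq C\cE$. A non-zero section cannot vanish on every hyperplane section of $S$. So the numbers $h^0(S,G'(-j))$, $j\geq0$, decrease strictly until they reach zero, and they vanish for $j>C\cE$. As in Step 3,
$$h^0(M_m,G'(-j))\leq\sum_{i\geq j}h^0(M_{m-1},G'(-i)).$$
Induction gives $h^0(M,G')\leq C\cE(1+\cE)^{n-2}$.
\hfill $\Box$

\medskip

{\bf Proof of Theorem 1.2. } Let $a$ be the largest rank of a trivial direct summand of $E$. Theorem 4.1 gives $r-a\leq C\YM(H(t))^{n-1}$ along Donaldson's heat flow. Let $t\to\infty$ and use (\ref{limit}).
\hfill $\Box$

\section{The slope and the Higgs field}

The discriminant controls only the trace-free curvature. We show that it also controls the trace, after a twist by a line bundle. We give $H^2(M,\mathbb{R})$ the $L^2$ norm of harmonic representatives.

\medskip

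{\bf Proposition 5.1. } {\it Let $(M,\omega)$ be a simply connected compact K\"ahler manifold. Let $E$ be a reflexive sheaf of rank $r$, with a smooth Hermitian metric $H$ outside its singular set $\Sigma$, such that $\|F^0_H\|<\infty$. There are a holomorphic line bundle $L$, and a smooth Hermitian metric $H'$ on $E\otimes L^{-1}$ outside $\Sigma$, with $\YM(H')\leq C\|F_H^0\|^2$.}

\medskip

{\bf Proof. } By the Hurewicz theorem, we may fix smooth maps $u_k:S^2\to M$ whose classes form a basis of $H_2(M,\mathbb{Z})$ modulo torsion. The group $H^2(M,\mathbb{Z})$ is the dual lattice. Put $\nu=c_1(E)/r$, and let $\nu_k$ be its value on $u_k$.

Take the diffeomorphisms $f_\theta$ of Section 2 for $Y=M$. The set $\Sigma$ has real codimension at least six, so the spheres $f_\theta\circ u_k$ avoid it for almost every $\theta$. By (\ref{avg}), we can choose such a $\theta$ for which the pulled back connections satisfy $\int_{S^2}|F^0|^2\leq C\|F^0_H\|^2$ for all $k$.

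Give $S^2=\mathbb{P}^1$ the round metric of area one. Add a scalar one-form to the $k$-th connection so that the trace of its curvature becomes constant. The resulting unitary connection defines a holomorphic bundle $\bigoplus\cO(a_i)$, with $a_i\in\mathbb{Z}$ and $\sum a_i=r\nu_k$. The inequality of Atiyah and Bott \cite{AB} says that its energy is at least $4\pi^2\sum a_i^2$. Let $p$ be the integer part of $\nu_k$. Since $(a_i-p)(a_i-p-1)\geq0$, we get
$$\frac1{4\pi^2}\int_{S^2}|F^0|^2\geq\sum_ia_i^2-r\nu_k^2\geq r(\nu_k-p)(p+1-\nu_k)\geq\frac r2\operatorname{dist}(\nu_k,\mathbb{Z}).$$
So there is $\xi\in H^2(M,\mathbb{Z})$ with
\begin{equation}\label{near}
|\nu-\xi|\leq C\min\{1,\ r^{-1}\|F^0_H\|^2\}.
\end{equation}

The integral classes of type $(1,1)$ form a saturated sublattice of $H^2(M,\mathbb{Z})$. Fix an integral linear projection onto it. This projection fixes $\nu$. So we may replace $\xi$ by its projection, at the cost of changing $C$, and then $\xi=c_1(L)$ for a holomorphic line bundle $L$.

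Take the tensor product of $H$ with any metric on $L^{-1}$. Change it conformally on $M\setminus\Sigma$ so that it induces on $\det(E\otimes L^{-1})$ a metric with harmonic curvature. The resulting metric $H'$ satisfies
$$\YM(H')=\|F^0_H\|^2+4\pi^2r|\nu-\xi|^2\leq C\|F^0_H\|^2,$$
by (\ref{near}).
\hfill $\Box$

\medskip

In the rest of this section, $(E,\phi)$ is a Higgs bundle of rank $r$ on a compact K\"ahler manifold $(M,\omega)$, and $H$ is a Hermitian-Einstein metric on it. In a local unitary coframe, write $\phi=\sum\phi_i\vartheta^i$. The Hermitian-Einstein equation reads
\begin{equation}\label{HE}
K:=\sqrt{-1}\Lambda_\omega F_H=c\,\mathrm{Id}+\sum_i(\phi_i^*\phi_i-\phi_i\phi_i^*),
\end{equation}
where $c$ is a constant. The usual $C^0$ estimate for $\phi$ (compare \cite[Lemma 2.3]{LZ}) uses the Hilbert-Schmidt norm and depends on the rank. We need the following substitute.

\medskip

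{\bf Lemma 5.2. } {\it If $\phi^{(\ell)}=0$, then $|\phi|_{\op}\leq b$, where $b$ depends only on $(M,\omega)$ and $\ell$.}

\medskip

{\bf Proof. } We may assume that $\phi\neq0$. Put $m_k=|\phi^{(k)}|_{\op}$, so that $m_0=1$ and $m_\ell=0$. Let $\beta=(2n+2)^{1/4}$. Let $m$ be the maximum of $\beta^km_k(x)^{1/k}$ over $x\in M$ and $1\leq k<\ell$, and fix $x$ and $k$ at which it is attained. At $x$ we have $m_j\leq m^j\beta^{-j^2}$ for $0\leq j\leq\ell$, with equality for $j=k$. Hence
\begin{equation}\label{ratios}
\frac{m_k}{m_{k-1}}\geq m\beta^{1-2k},\qquad\frac{m_{k+1}}{m_k}\leq m\beta^{-1-2k}.
\end{equation}

Choose unit vectors $u,v$ at $x$ with $\phi^{(k)}u=m_kv$ and $(\phi^{(k)})^*v=m_ku$. Extend them by parallel transport along radial geodesics. The function $\operatorname{Re}\langle\phi^{(k)}u,v\rangle$ has a local maximum at $x$. The first derivatives and the Laplacians of $u$ and $v$ vanish there, so
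$$\operatorname{Re}\big\langle(\nabla^*\nabla\phi^{(k)})u,v\big\rangle\geq0\quad\text{at }x .$$
Since $\phi^{(k)}$ is holomorphic, $\nabla^*\nabla\phi^{(k)}$ is the sum of $K\phi^{(k)}-\phi^{(k)}K$ and a Ricci curvature term of operator norm at most $Cm_k$. Therefore $\langle Ku,u\rangle-\langle Kv,v\rangle\leq C$. By (\ref{HE}), this implies
\begin{equation}\label{gain}
\sum_i|\phi_iu|^2-\sum_i|\phi_i^*u|^2-\sum_i|\phi_iv|^2\leq C .
\end{equation}

The first sum is at least $(m_k/m_{k-1})^2$, because $\phi^{(k)}u=\phi^{(k-1)}(\phi u)$. The last sum equals $|\phi^{(k+1)}u|^2/m_k^2$, which is at most $(m_{k+1}/m_k)^2$. Finally $\phi_i^*u=m_k^{-1}(\phi^{(k)}\phi_i)^*v$, so the middle sum is at most $n(m_{k+1}/m_k)^2$. By (\ref{ratios}) and the choice of $\beta$, the left hand side of (\ref{gain}) is at least $\frac12m^2\beta^{2-4k}$. So $m\leq C$, and $|\phi|_{\op}\leq m/\beta$ everywhere.
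\hfill $\Box$

\medskip

{\bf Proposition 5.3. } {\it Suppose that $M$ is simply connected and $|\phi|_{\op}\leq b$. Then the Chern connection of $H$ satisfies $\|F^0_H\|^2\leq C\Delta(E)/r$, where $C$ depends only on $(M,\omega)$ and $b$.}

\medskip

{\bf Proof. } The holomorphic one-form $\tr\phi$ vanishes. Put $\psi=\phi+\phi^*$ and $D=\nabla+\psi$, where $\nabla$ is the Chern connection. The $(1,1)$-part of $F_D$ is $F_H+[\phi,\phi^*]$. Simpson's Chern-Weil formula (\cite[Proposition 3.4]{Si}) is (\ref{CW}) with $F_D^0$ in place of $F^0_H$. It therefore suffices to show that $\|\psi\|\leq C\|F_D^0\|$, since $\|[\phi,\phi^*]\|\leq Cb\|\psi\|$.

Apply Lemma 2.2 to the connection induced by $D$ on $V=\operatorname{End}E$. Its self-adjoint part is $\psi_V=\operatorname{ad}\psi$, and its curvature is $\operatorname{ad}F_D^0$. Since $\overline\partial\phi=0$, the K\"ahler identities give $\nabla^*\psi_V=0$. Thus $2\operatorname{Re}\langle\nabla\Phi,\psi_V\Phi\rangle$ is a divergence, and
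$$\|D\Phi\|^2=\|\nabla\Phi\|^2+\|\psi_V\Phi\|^2 .$$
At each point, with $P$ as in Lemma 2.2,
$$|\psi_V|\leq C|\psi_VP|\leq C|\psi_V\Phi|+C\sigma .$$
By (\ref{frame}), $\|\operatorname{ad}\psi\|\leq C\|\operatorname{ad}F^0_D\|$. Every trace-free endomorphism $X$ of $E$ satisfies $|\operatorname{ad}X|^2=2r|X|^2$. Hence $\|\psi\|\leq C\|F^0_D\|$.
\hfill $\Box$

\section{Proof of Theorems 1.1 and 1.3}

{\bf Proof of Theorem 1.1 (1). } The double dual of a stable torsion-free sheaf is stable, and $\Delta(E^{**})\leq\Delta(E)$. So we may assume that $E$ is reflexive. By Bando and Siu \cite{BS}, $E$ has a Hermitian-Einstein metric $H$ on its locally free locus, with square integrable curvature. Formula (\ref{CW}) remains valid for this metric (\cite{SW}). We use only the inequality $\|F^0_H\|^2\leq C\Delta(E)/r$.

Let $p:\tilde M\to M$ be the universal cover. It is compact, and it is projective if $M$ is. Apply Proposition 5.1 to $(p^*E,p^*H)$, and then Theorem 4.1. We obtain a line bundle $L$ on $\tilde M$ and a splitting
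\begin{equation}\label{cover}
p^*E\simeq L^{\oplus a}\oplus E',\qquad r-a\leq C\Big(\frac{\Delta(E)}r\Big)^{n-1}.
\end{equation}

Suppose that $a>0$. Since $p^*E$ is semistable for $p^*\omega$, its summand $L$ has the same slope. The bundle $p^*p_*L$ is the direct sum of the translates of $L$ under the deck group. So $p_*L$ is semistable of slope $\mu(E)$. The projection $p^*E\to L$ gives a non-zero map $E\to p_*L$, and this map is injective because $E$ is stable. Hence $r\leq|\pi_1(M)|$, contrary to the hypothesis.

Therefore $a=0$, and (\ref{cover}) becomes $r^n\leq C\Delta(E)^{n-1}$.
\hfill $\Box$

\medskip

{\bf Proof of Theorem 1.3. } By Simpson's theorem \cite{Si}, $(E,\phi)$ has a Hermitian-Einstein metric. Twisting by a line bundle preserves stability and $\Delta$. By Lemma 5.2 and Propositions 5.3 and 5.1, we may thus assume that $E$ has a metric of energy $\cE\leq C\Delta(E)/r$, where $C$ depends on $\ell$.

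Let $C_2$ be the constant of Theorem 4.1, and suppose that $r>2C_2\cE^{n-1}$. Then $h^0(M,E)>h^0(M,E\otimes\Omega^1_M)$, so there is a non-zero holomorphic section $s$ with $\phi(s)=0$. It generates a $\phi$-invariant subsheaf of rank one and degree zero. Since $r\geq2$, stability gives $\mu(E)>0$. The same argument for the dual Higgs bundle gives $\mu(E)<0$. This contradiction shows that $r\leq C(\Delta(E)/r)^{n-1}$.
\hfill $\Box$

\medskip

{\bf Proof of Theorem 1.1 (2). } We use elementary transformations of trivial bundles, a construction of Maruyama \cite{Ma}. After scaling $\omega$, assume that $[\omega]=c_1(\cO(1))$ with $\cO(1)$ very ample, and put $v=[\omega]^n$. Let $X\subset M$ be a smooth hyperplane section. For $d\geq1$, let $W=H^0(X,\cO_X(d))$, and define $E_d$ by
$$0\to E_d\to W\otimes\cO_M\to\cO_X(d)\to0 .$$
Then $E_d$ is locally free and $H^0(M,E_d)=0$. Its rank $r=\dim W$ is asymptotic to $vd^{n-1}/(n-1)!$. We have $c_1(E_d)=-[\omega]$ and $\ch_2(E_d)=-\frac{2d-1}2[\omega]^2$, so
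$$\Delta(E_d)=\big(1+(2d-1)r\big)v\leq Cr^{\frac n{n-1}} .$$
It remains to show that $E_d$ is stable when $r>v$.

Suppose that $G\subset E_d$ is saturated, of rank $0<\rho<r$, with $\mu(G)\geq\mu(E_d)$. Then
\begin{equation}\label{q}
q:=-\deg G\leq\rho v/r<v .
\end{equation}
Let $\overline G$ be the saturation of $G$ in $W\otimes\cO_M$. Then $\deg\overline G\leq0$ and $G=\overline G\cap E_d$. If $\overline G\neq G$, the quotient $\overline G/G$ is a non-zero subsheaf of $\cO_X(d)$. This gives $\deg G=\deg\overline G-v\leq-v$, contrary to (\ref{q}). Hence $Q=(W\otimes\cO_M)/G$ is torsion-free. It is globally generated, of rank $r-\rho$ and degree $q$, and $W$ embeds in $H^0(M,Q)$.

Take a general flag of linear sections $M_m$, ending with a curve $Z$. The bundle $Q|_Z$ is globally generated, so its subbundles have degree at most $q<v$. Thus $H^0(Z,Q(-j))=0$ for $j\geq1$. By induction the same holds on every $M_m$, and so $H^0(M,Q)$ embeds in $H^0(Z,Q)$. A general map $\cO_Z^{\oplus(r-\rho)}\to Q|_Z$ is injective, with cokernel of length $q$. Therefore
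$$r\leq h^0(Z,Q)\leq r-\rho+q .$$
So $\rho\leq q$, and (\ref{q}) gives $r\leq v$. This proves stability for $r>v$.
\hfill $\Box$

\medskip

Since $e(E_d)\leq Cd$, these bundles also show that the exponent in Theorem 1.2 is optimal.

\medskip

{\bf Proof of Theorem 1.1 (3). } An irreducible unitary representation of $\pi_1(M)$ defines a stable bundle with $\Delta=0$. We may therefore assume that the irreducible representations of the finite quotients of $\pi_1(M)$ have bounded dimension. By a theorem of Isaacs and Passman (\cite[Chapter 12]{Is}), these quotients then have abelian subgroups of bounded index. A finitely generated group has only finitely many subgroups of each index. So some subgroup of finite index in $\pi_1(M)$ has infinite abelianization, and there is a finite Galois cover $p:M'\to M$ with $b_1(M')>0$.

Let $\alpha:M'\to T$ be the Albanese map. The deck group acts on $T$ compatibly with $\alpha$. Choose an ample line bundle $L$ on $T$ whose class is invariant under the deck group. Give it a metric whose Chern form $\gamma$ is translation invariant. Then $\alpha^*\gamma=p^*\gamma_0$ for a non-zero semipositive form $\gamma_0$ on $M$.

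Let $[k]:T\to T$ be multiplication by $k$. Since $[k]^*\gamma=k^2\gamma$, the natural metric on $p_*\alpha^*[k]_*L$ satisfies
$$\frac{\sqrt{-1}}{2\pi}F=k^{-2}\gamma_0\otimes\mathrm{Id}.$$
Let $E$ be a summand with irreducible holonomy. Its metric is conformal to a Hermitian-Einstein metric, so $E$ is stable. Moreover $\Delta(E)=0$. The degree of $E$ is the positive integer $k^{-2}\rank(E)\,[\gamma_0]\cdot[\omega]^{n-1}$. Hence $\rank E\to\infty$ as $k\to\infty$.
\hfill $\Box$

\medskip

Up to normalization, the Le Potier function of a polarized surface is the upper semicontinuous envelope of the function which assigns to $\mu$ the supremum of $\ch_2/\rank$ over semistable sheaves of slope $\mu$. Its value at $\mu=0$ is $0$, and this value is attained by the structure sheaf.

\medskip

{\bf Corollary 6.1. } {\it Let $M$ be a smooth polarized surface with finite fundamental group. There is $\delta>0$ such that every semistable torsion-free sheaf $E$ with $0<|\mu(E)|<\delta$ satisfies $\ch_2(E)\leq-\delta\rank E$. In particular, the Le Potier function of $M$ is discontinuous at zero.}

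\medskip

{\bf Proof. } Rank and $\ch_2$ are additive in a Jordan-H\"older filtration, so we may assume that $E$ is stable. Its degree is a non-zero integer. If $\delta<1/|\pi_1(M)|$, its rank $r$ therefore exceeds $|\pi_1(M)|$. The Hodge index theorem and Theorem 1.1 give
$$\frac{\ch_2(E)}r=\frac{c_1(E)^2-\Delta(E)}{2r^2}\leq\frac{\mu(E)^2}{2[\omega]^2}-\frac\epsilon2,$$
which is at most $-\delta$ when $\delta$ is small.
\hfill $\Box$

\end{document}
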